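\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\n}{\mathfrak n}
\newcommand{\p}{\mathfrak p}
\newcommand{\uu}{\mathfrak u}
\newcommand{\kk}{\mathfrak k}
\newcommand{\dd}{\mathfrak d}
\newcommand{\zz}{\mathfrak z}
\newcommand{\mm}{\mathfrak m}
\newcommand{\cc}{\mathfrak c}
\newcommand{\Ls}{L\mathfrak s}

\begin{document}

\subjclass[2020]{53D17, 13F60, 37J35}
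\keywords{Poisson--Lie group, loop group, cluster algebra, Belavin--Drinfeld triple, integrable system}
\title[Exotic cluster structures on loop groups]{Exotic Cluster Structures on Loop Groups with Arbitrary Trigonometric Belavin--Drinfeld Data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Gekhtman, Shapiro and Vainshtein conjectured that each constant R-matrix in the Belavin--Drinfeld list comes with a compatible cluster structure on a simple Lie group. We prove an analogue for all trigonometric R-matrices with spectral parameter, in every Lie type and with no condition on the Belavin--Drinfeld triple. The polynomial loop group with the corresponding Sklyanin bracket is exhausted by the closures of finite dimensional Poisson varieties. Each of them is a level set of a monomial Casimir function in a cluster variety, and on each of them the spectral invariants form a completely integrable system. The cluster structures are constructed for all symmetrizable Kac--Moody groups, by a reduction to triples of minimal size.
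\end{abstract}

\maketitle

\section{Introduction}

Which Poisson brackets on a Lie group come from cluster structures? On a simple complex group, the standard Poisson--Lie bracket is compatible with the cluster structure of \cite{BFZ}. Gekhtman, Shapiro and Vainshtein \cite{GSV1} conjectured that every bracket in the Belavin--Drinfeld (BD) classification has a compatible cluster structure of its own, whose upper cluster algebra is the ring of regular functions. The structures attached to nontrivial BD triples are called exotic.

Eisner \cite{E1,E2} proved the conjecture for $SL_n$ and triples of minimal size. It is now known for $SL_n$ with aperiodic data \cite{GSV2,GSV3}. Eisner and Stella \cite{ES} constructed seeds for aperiodic data in all types, and proved the conjecture for $Sp_{2n}$. The constructions known for periodic data need generalized exchange relations \cite{GSV4}.

These results concern constant R-matrices. The main theorem of Belavin and Drinfeld \cite{BD} is about R-matrices with a spectral parameter, the ones that produce integrable lattice models. The trigonometric ones are indexed by triples on \emph{affine} Dynkin diagrams, and their brackets live on loop groups. For the trivial triple, cluster structures on the double Bruhat cells were found by Williams \cite{W2} and developed by Shen and Weng \cite{SW}. They carry the cluster integrable systems of Goncharov--Kenyon and Fock--Marshakov in type $A$ \cite{GK,FM}, and the relativistic Toda systems of \cite{W1}. To our knowledge, no nontrivial trigonometric triple has been treated.

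This paper treats all of them. We define exotic double Bruhat cells in any symmetrizable Kac--Moody group and construct on them cluster structures that are regular, complete and compatible with the whole BD class (Theorem \ref{thm:main}). For a loop group, the closures of these cells exhaust the group, whatever the triple is. Neither an aperiodicity condition nor generalized exchange relations are needed. We then find an exhausting family of cells on which the spectral invariants are completely integrable (Theorem \ref{thm:loop}). So every trigonometric solution of the classical Yang--Baxter equation gives cluster integrable systems.

Our log canonical chart comes from a Kac--Moody version of the Poisson map of \cite{GSV3}. That map multiplies on the two sides by elements of opposite unipotent subgroups, and it is birational only for aperiodic data. An infinite Weyl group has room for cells on which the left and the right data do not interact. There one can use the same unipotent subgroup on both sides, and the map is always invertible. The remaining divisors are described one at a time, by reducing to a triple of minimal size.

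\section{Background and main results}

\subsection{Cluster structures}\label{sub:cluster}

We use the description of cluster varieties by blow-ups of toric varieties, due to Gross, Hacking and Keel \cite{GHK}. It covers cluster algebras and cluster Poisson varieties at once.

Let $Y$ be a smooth irreducible complex Poisson variety. A \emph{chart} is a subgroup $M\subset\C(Y)^*$ with a basis that freely generates the field $\C(Y)$. It is \emph{log canonical} if $\{m,m'\}=\omega(m,m')mm'$ for all $m,m'\in M$, with $\omega(m,m')\in\C$.

A \emph{pair} $(\nu,X)$ consists of a surjective homomorphism $\nu:M\to\Z$ and a primitive element $X\in\ker\nu$. Choose $m_1\in M$ with $\nu(m_1)=1$. The \emph{valuation of the pair} is
\[
\val_{\nu,X}\Big(\sum_j f_jm_1^j\Big)=\min_j\,(j+\ord_{1+X}f_j),\qquad f_j\in\C[\ker\nu].
\]
It is the order of vanishing along the prime ideal $(m_1,1+X)$ of $\C[\ker\nu][m_1]$, and it does not change if $X$ is inverted. The pair is \emph{compatible} if $\omega(\cdot,X)=d\nu$ for a rational $d>0$.

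A \emph{seed on $Y$} is a log canonical chart $M$ with compatible pairs $(\nu_k,X_k)_{k\in I}$ such that the $X_k$ are multiplicatively independent, and the valuations of the prime divisors of $Y$ are exactly those of the torus $\Spec\C[M]$ together with the $\val_{\nu_k,X_k}$. Its exchange matrix is $b_{kj}=\nu_j(X_k)$. The adjacent chart in direction $k$ is
\[
M_k=\{m(1+X_k)^{-\nu_k(m)}:m\in M\}.
\]
By Lemma \ref{lem:mut}, $M_k$ carries a seed on $Y$, given by the usual mutation rule. A \emph{cluster structure} $\mathcal C$ on $Y$ is a mutation class of seeds. Every prime divisor of $Y$ appears in the torus of $M$ or of some $M_k$, and all divisors of these tori appear in $Y$. Hence
\begin{equation}\label{eq:complete}
\mathcal O(Y)=\bigcap_{M\in\mathcal C}\C[M].
\end{equation}
Thus compatibility, regularity and completeness are all built into the definition. The number of \emph{stable variables} is $\rank M-|I|$. The \emph{global toric action} is the action of $\Hom(M/\langle X_k\rangle_{k\in I},\C^*)$.

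The structure is of \emph{type $\mathcal X$} if the $X_k$ are part of a basis of $M$. Then $Y$ is, up to codimension two, a cluster Poisson variety in the sense of Fock and Goncharov. It is of \emph{type $\mathcal A$} if $(\nu_k):M\to\Z^I$ is onto. Then a basis $(x_j)$ with $\nu_k(x_j)=\delta_{kj}$ is an extended cluster, and the exponents of the $X_k$ form an extended exchange matrix of full rank. In this case \eqref{eq:complete} says that $\mathcal O(Y)$ is the upper cluster algebra, with stable variables inverted. In general, replacing $M$ by $M\oplus\Z^I$ and $\nu_k$ by $\nu_k\oplus e_k^*$ presents $\mathcal O(Y)$ as the degree zero part of an upper cluster algebra.

\subsection{Poisson--Lie groups}

Let $\g=\n_-\oplus\h\oplus\n_+$ be a symmetrizable Kac--Moody algebra, and write $a=a_-+a_0+a_+$ for $a\in\g$. Denote by $\Delta$ its simple roots, by $\Phi$ its roots, by $Q,Q^\vee$ its root and coroot lattices, and by $W$ its Weyl group. A standard invariant form $(\ ,\ )$ identifies $\h$ with $\h^*$.

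Let $G$ be the simply connected minimal Kac--Moody group, an ind-group with Lie algebra $\g$ \cite{Ku}. It has Borel subgroups $B_\pm=HN_\pm$ and root subgroups $x_{\pm\alpha}(t)$, $\alpha\in\Delta$. We write $\dot w$ for a representative of $w\in W$. Tangent vectors are identified with elements of $\g$ by right translation, and covectors are represented by elements of $\g$ through the form.

A \emph{BD triple} $T=(\Gamma_1,\Gamma_2,\gamma)$ is an isometry $\gamma:\Gamma_1\to\Gamma_2$ between subsets of $\Delta$ such that every $\gamma$-orbit eventually leaves $\Gamma_1$. We assume that $\Gamma_1$ has finite type, which is automatic if $\g$ is affine. Put $k_T=|\Delta\setminus\Gamma_1|$. Let $\Phi_i$, $W_i$, $w_i$ and $G_i$ be the root system, Weyl group, longest element and semisimple subgroup of $\Gamma_i$. Let
\[
P_1=HG_1U_1\supset B_+,\qquad P_2=HG_2U_2\supset B_-
\]
be the parabolic subgroups, with unipotent radicals $U_1,U_2$.

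The rule $x_{\pm\alpha}(t)\mapsto x_{\pm\gamma\alpha}(t)$ defines an isomorphism $\gamma:G_1\to G_2$. We extend it to $G_1U_1$ by $\gamma(U_1)=1$. It then restricts to a nilpotent endomorphism of $N_+$. Its differential is extended to $\g$ by zero on $\g_1^\perp$, and $\gamma^*$ is the adjoint map. So $\gamma$ is a Lie algebra homomorphism on $\p_1$, and $\gamma\gamma^*$ is the orthogonal projection onto $\g_2$.

The R-matrices in the class of $T$ are given by the operators
\begin{equation}\label{eq:R}
R_+a=R_0a_0+\frac1{1-\gamma}a_+-\frac{\gamma^*}{1-\gamma^*}a_-,\qquad R_-=R_+-1,
\end{equation}
where $R_0$ is an operator on $\h$ with
\begin{equation}\label{eq:R0}
R_0+R_0^*=1,\qquad \alpha(R_0h)=(\gamma\alpha)(R_0h-h)\quad(\alpha\in\Gamma_1,\ h\in\h).
\end{equation}
Note that $R_-$ vanishes on $\uu_1$. Let $K=\{(gu_1,\gamma(g)u_2):g\in G_1,\ u_i\in U_i\}$, with Lie algebra $\kk$. Formulas \eqref{eq:R} and \eqref{eq:R0} give
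\begin{equation}\label{eq:d}
\dd_-:=\{(R_+a,R_-a):a\in\g\}=\kk+\{(R_0h,R_0h-h):h\in\h\}.
\end{equation}
This is a complement to the diagonal in $\g\oplus\g$. Its elements $(p_1,p_2)$ lie in $\p_1\oplus\p_2$ and satisfy $\gamma p_1=\gamma\gamma^*p_2$.

Take a second triple $T'$, and mark its data with primes. The Sklyanin bracket is $\{f_1,f_2\}(y)=(\pi_y\nabla f_1,\nabla f_2)$, where
\begin{equation}\label{eq:pi}
\pi_y=\Ad_yR'_\pm\Ad_y^{-1}-R_\pm .
\end{equation}
Both signs give the same operator, and it has finite rank. The Poisson--Lie case is $R'_\pm=R_\pm$.

For trivial triples and any $R_0,R_0'$, the double Bruhat cells $G^{u,v}=B_+uB_+\cap B_-vB_-$ are Poisson subvarieties. The map $x\mapsto(xB_+,xB_-)$ makes $G^{u,v}$ an $H$-torsor over the open set of opposite pairs in a product of two Schubert cells. Define $h_\pm:G^{u,v}\to H$ by $x\in N_+\dot uh_+N_+\cap N_-\dot vh_-N_-$.

A \emph{double reduced word} $\mathbf i=(\varepsilon_1\alpha_1,\dots,\varepsilon_\ell\alpha_\ell)$ has $\alpha_a\in\Delta$ and $\varepsilon_a=\pm1$. Its negative letters form a reduced word for $u$ and its positive letters one for $v$. It gives an open embedding
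\[
(\C^*)^\ell\times H\to G^{u,v},\qquad(t,h)\mapsto x_{\varepsilon_1\alpha_1}(t_1)\cdots x_{\varepsilon_\ell\alpha_\ell}(t_\ell)\,h .
\]
Let $M_{\mathbf i}$ be the character group of this torus. Let $a^+$ be the next index after $a$ with the same simple root. Each $x\in G^{u,v}$ determines a chain of pairs of flags from $(B_+,B_-)$ to $(xB_+,xB_-)$, in which a letter $-\alpha$ moves the first flag, and a letter $\alpha$ the second, by a step of type $\alpha$.

The following is the standard cluster structure in the language of Section \ref{sub:cluster}. See \cite{W2} and \cite{SW}, and \cite{BFZ,FG} for finite type.

\begin{prop}\label{prop:std}
Let $T,T'$ be trivial.
\begin{enumerate}
\item The chart $M_{\mathbf i}$ carries a seed on $G^{u,v}$, indexed by the $a$ for which $a^+$ exists. Up to inversion, $X_a=t_a^{-\varepsilon_a}t_{a^+}^{\varepsilon_{a^+}}$. The $a$-th divisor is the closure of the set where the $a$-th pair of flags is the first that is not opposite. In particular $\nu_a(t_a)=-1$, and $\nu_a(t_b)=0$ for $b<a$.
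\item If $\alpha_a,\alpha_b$ are adjacent in the Dynkin diagram, $a<b<a^+<b^+$ and $\varepsilon_b=\varepsilon_{a^+}$, then $\nu_a(X_b)\ne0$.
\item The seeds of all double reduced words are mutation equivalent.
\item The structure is of type $\mathcal A$. Up to scalars, the common kernel of the $\nu_a$ consists of the functions $h_+^\lambda h_-^\mu$, where $\lambda,\mu$ are characters of $H$.
\end{enumerate}
\end{prop}

Now let $\g$ be affine. The derived group $G^{\rm der}$ is the kernel of a character $q$ of $G$. Its quotient by a central one-dimensional torus $C$ is the polynomial loop group $LS$ of a simply connected simple group $S$, possibly twisted by a diagram automorphism. Its elements are maps $\zeta\mapsto y(\zeta)$ from $\C^*$ to $S$.

By the theorem of Belavin and Drinfeld \cite{BD} (see also \cite{AM}), every trigonometric solution of the classical Yang--Baxter equation is equivalent to the kernel of an operator \eqref{eq:R} on such a loop algebra $\Ls$. Here $R_0$ satisfies \eqref{eq:R0} on the Cartan subalgebra $\h_0$ of $\Ls$. It lifts to $\h$ as follows. Write $\h=\h_0\oplus\C c\oplus\C d$, with $c$ central and $c,d$ a hyperbolic pair orthogonal to $\h_0$. Add to the tensor of $R_0$ the terms $d\otimes c+c\otimes x-x\otimes c$, where $(\gamma\alpha-\alpha)(x)=(\gamma\alpha)(d)$ for $\alpha\in\Gamma_1$. Such an $x\in\h$ exists because the $\gamma\alpha-\alpha$ are linearly independent. The lifted operators $R_\pm$ preserve $[\g,\g]$ and $\C c$. For $R'_\pm=R_\pm$, the function $q$ is then a Casimir, and \eqref{eq:pi} induces the trigonometric Sklyanin bracket on $LS$.

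The \emph{spectral invariants} are the Laurent coefficients of $\chi(y(\zeta))$, where $\chi$ runs over the regular class functions on $S$.

\subsection{Main results and outline}

Call $u\in W$ \emph{admissible} for $(T,T')$ if $u=w_1u_0w_1'$ with lengths adding, and every simple reflection occurs in $u_0$. The first condition is equivalent to
\begin{equation}\label{eq:free}
u^{-1}\Phi_1^-\subset\Phi^+\setminus\Phi_1',\qquad u\,\Phi_1'^-\subset\Phi^+\setminus\Phi_1 .
\end{equation}
Every $y\in P_1uP_1'$ can be written as $y=p\dot uhp'$, with $p\in G_1U_1$, $h\in H$ and $p'\in G_1'U_1'$. For admissible $u$ and arbitrary $v\in W$, define the \emph{exotic double Bruhat cell}
\begin{equation}\label{eq:cell}
G^{u,v}_{T,T'}=\{y=p\dot uhp' :\ \gamma(p)^{-1}\,y\,\gamma'(p')^{-1}\in B_-vB_-\}.
\end{equation}
As $v$ varies, these cells partition $P_1uP_1'$. The definition is modelled on Yakimov's description of symplectic leaves by double cosets \cite{Y}.

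\begin{thm}\label{thm:main}
Let $\g$ be a symmetrizable Kac--Moody algebra and $T,T'$ BD triples. Let $u$ be admissible and $v\in W$. Then $Y=G^{u,v}_{T,T'}$ is a smooth irreducible Poisson subvariety of $G$, of dimension $\ell(u)+\ell(v)+\dim H$. It carries a cluster structure $\mathcal C$, which is the same for all $R_0,R_0'$. Moreover:
\begin{enumerate}
\item $\mathcal C$ descends to the quotient of $Y$ by any closed central subgroup of $G$. In the adjoint group it is of type $\mathcal X$, with $k_T+k_{T'}$ stable variables. Its global toric action there is the two-sided action of $H_T\times H_{T'}$, where $H_T$ is the subtorus of the adjoint torus given by $h^\alpha=h^{\gamma\alpha}$, $\alpha\in\Gamma_1$.
\item On $Y$ itself, $\mathcal C$ is of type $\mathcal A$ if and only if the vectors
\[
(u^{-1}\alpha^\vee,v^{-1}(\gamma\alpha)^\vee),\ \alpha\in\Gamma_1,\qquad(\alpha^\vee,(\gamma'\alpha)^\vee),\ \alpha\in\Gamma_1',
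\]
are part of a basis of $Q^\vee\oplus Q^\vee$.
\item Let $\g$ be affine and $\ell(u)$ large enough. Then any bracket for which all charts of $\mathcal C$ are log canonical is a multiple of \eqref{eq:pi} plus a constant bivector of the global toric action.
\end{enumerate}
\end{thm}

In an affine Weyl group, a translation $\tau$ acts on real roots by $\tau\beta=\beta+k_\tau(\beta)\delta$, where $\delta$ is the basic imaginary root. It is \emph{regular} if $k_\tau(\beta)\ne0$ for all real roots $\beta$.

\begin{thm}\label{thm:loop}
Take any trigonometric R-matrix, with triple $T$, and put
\[
Z^{u,v}=(G^{u,v}_{T,T}\cap G^{\rm der})/C\subset LS .
\]
This is the level set $q=1$ of a monomial Casimir function in the cluster variety $G^{u,v}_{T,T}/C$.
\begin{enumerate}
\item Any finite dimensional subvariety of $LS$ lies in the closure of $Z^{u,v}$ whenever $u$ is admissible and $\ell(u),\ell(v)$ are large enough.
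\item Let $\tau_1,\tau_2$ be regular translations with $k_{\tau_1}>0$ on $\Gamma_1$ and $k_{\tau_2}<0$ on $\Gamma_2$, and let $\ell(\tau_1)$ be large enough. Put $u=\tau_1w_1$ and $v=\tau_2w_2$. Then $u$ is admissible, and the spectral invariants form a completely integrable system on $Z^{u,v}$. That is, they commute and have transcendence degree $\dim Z^{u,v}-\frac12\rank\pi$.
\end{enumerate}
\end{thm}

The roots in $\Gamma_i$ are linearly independent on $\h_0$, so there are translations as in (2) of arbitrarily large length. By (1), the closures of the integrable cells therefore exhaust $LS$.

We make no claim about cells with non-admissible $u$. In a finite dimensional group the dense cell need not be admissible, so the original conjecture for periodic data is not addressed here.

Section \ref{sec:chart} constructs the log canonical chart. Theorem \ref{thm:main} is proved in Section \ref{sec:structure} and Theorem \ref{thm:loop} in Section \ref{sec:int}. The lemmas they use are collected in Section \ref{sec:tech}.

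\section{A log canonical chart}\label{sec:chart}

\subsection{Constructing the chart}

By \eqref{eq:free}, the groups $P_1\cap uP_1'u^{-1}$ and $u^{-1}P_1u\cap P_1'$ project onto the lower Borel subgroups of the Levi quotients of $P_1$ and $P_1'$. Put $B_1^-=G_1\cap B_-$. For $y=p\dot uhp'$, the images $\bar p\in G_1$ and $\bar p'\in G_1'$ thus give well defined flags
\[
\varphi(y)=\bar pB_1^-\in G_1/B_1^-,\qquad\varphi'(y)=B_1'^-\bar p'\in B_1'^-\backslash G_1' .
\]
In particular, the condition in \eqref{eq:cell} does not depend on the factorization of $y$. The morphism $\varphi$ is left $P_1$-equivariant and right $P_1'$-invariant, and symmetrically for $\varphi'$. For $w\in W_1$ and $w'\in W_1'$, the set $B_+wuw'B_+$ is the preimage under $(\varphi,\varphi')$ of a product of Schubert cells of codimensions $\ell(w)$ and $\ell(w')$.

On the open cell, write $y=n\dot uhn'$ with $n,n'\in N_+$, and put
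\[
F(y)=\gamma(n)^{-1}\,y\,\gamma'(n')^{-1}.
\]
The two multipliers are regular functions of $\varphi(y)$ and $\varphi'(y)$. Since $\gamma$ is nilpotent, the Lang map $\Lambda(n)=\gamma(n)^{-1}n$ is a bijection of $N_+$, with inverse $n\mapsto\cdots\gamma^2(n)\gamma(n)n$. Hence $F$ is an automorphism of $B_+uB_+$, and for $x=n\dot uhn'$,
\begin{equation}\label{eq:Finv}
F^{-1}(x)=\cdots\gamma^2(n)\gamma(n)\;x\;\gamma'(n')\gamma'^2(n')\cdots .
\end{equation}
By \eqref{eq:cell}, $F$ restricts to an isomorphism $Y\cap B_+uB_+\to G^{u,v}$. By Lemma \ref{lem:smooth}, $Y$ is smooth and this subset is dense in it. We use $F$ to regard the $M_{\mathbf i}$ as charts on $Y$.

Inversion maps $G^{u,v}_{T,T'}$ onto $G^{u^{-1},v^{-1}}_{T',T}$, commutes with $F$, and changes the sign of the bracket. We use it to pass from statements about $T$ to statements about $T'$.

\subsection{The chart is log canonical}

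\begin{thm}\label{thm:poisson}
The map $F$ takes the bivector \eqref{eq:pi} to the bivector for the trivial triples with the same $R_0,R_0'$. Hence $Y$ is a Poisson subvariety, and the charts $M_{\mathbf i}$ are log canonical on it.
\end{thm}

\begin{proof}
The map $F$ is the composite of its left and right halves. By inversion, it is enough to show that $y\mapsto x=m^{-1}y$, with $m=\gamma(n)$, replaces $R_\pm$ by the operators $R^\emptyset_\pm$ of the trivial triple and keeps $R'_\pm$.

The tangent space to $B_+uB_+$ at $y$ is $\p_1+\Ad_y\p_1'$. It contains the image of $\pi_y$. Since $\gamma(\varphi(y))$ is the flag of $m$, a vector $\xi=p+\Ad_yp'$ gives $m^{-1}\delta m=(\Ad_m^{-1}\gamma p)_+$. So the differential of $y\mapsto x$ is
\begin{equation}\label{eq:diff}
\xi\mapsto\Ad_m^{-1}\xi-(\Ad_m^{-1}\gamma p)_+ .
\end{equation}

Let $b\in\g$ be a covector at $x$, and put $\kappa=\Ad_n\gamma^*b_-\in\p_1$. By \eqref{eq:free}, $\Ad_y^{-1}\kappa\in\uu_1'$. So $\kappa$ is orthogonal to $\Ad_y\p_1'$, and $R'_-\Ad_y^{-1}\kappa=0$. Using $\Ad_m^{-1}\gamma p=\gamma\Ad_n^{-1}p$, we see from \eqref{eq:diff} that $b$ pulls back to
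\[
a=\Ad_mb-\kappa .
\]

We now compute $R_\pm a$. Put $q_\pm=R_\pm^\emptyset b$, that is, $q_+=R_0b_0+b_+$ and $q_-=(R_0-1)b_0-b_-$. The operator $\gamma\Ad_{n^{-1}m}$ on the finite dimensional space $\n_+\cap\g_2$ preserves the filtration by height and induces $\gamma$ on its quotients. It is therefore nilpotent, and there is $z\in\n_+\cap\g_2$ with
\[
z=\big(\gamma\Ad_{n^{-1}m}(q_++z)\big)_+ .
\]
Put $p_1=\Ad_m(q_++z)-\kappa\in\p_1$ and $p_2=\Ad_m(q_-+z)\in\p_2$. Then $p_1-p_2=a$, and by \eqref{eq:R0},
\[
\Ad_m^{-1}\gamma p_1=\gamma R_0b_0+z-\gamma\gamma^*b_-=\gamma\gamma^*(q_-+z)=\Ad_m^{-1}\gamma\gamma^*p_2 .
\]
Also $p_1-R_0b_0\in\g_1+\uu_1$ and $p_2-(R_0-1)b_0\in\g_2+\uu_2$. These two differences thus form an element of $\kk$. By \eqref{eq:d}, $(p_1,p_2)=(R_+a,R_-a)$.

The two signs in \eqref{eq:pi} give
\[
\pi_ya\in-p_1+\Ad_y\p_1',\qquad\pi_ya=\Ad_yR'_-\Ad_x^{-1}b-p_2 .
\]
Since $(\Ad_m^{-1}\gamma p_1)_+=z$, the map \eqref{eq:diff} sends $\pi_ya$ to
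\[
\Ad_xR'_-\Ad_x^{-1}b-(q_-+z)+z=(\Ad_xR'_-\Ad_x^{-1}-R_-^\emptyset)\,b .\qedhere
\]
\end{proof}

\section{The cluster structure $\mathcal C$}\label{sec:structure}

\subsection{The new exchange relations}

By Lemma \ref{lem:reduce}, the prime divisors of $Y$ outside $B_+uB_+$ are
\[
D_\alpha=\overline{Y\cap B_+s_\alpha uB_+}\quad(\alpha\in\Gamma_1),\qquad D'_\alpha=\overline{Y\cap B_+us_\alpha B_+}\quad(\alpha\in\Gamma_1').
\]
Each of them will add one mutable vertex to the standard seed.

\begin{prop}\label{prop:new}
Let $\alpha\in\Gamma_1$ and $\beta=\gamma\alpha$. Choose a double reduced word $\mathbf i$ that starts with $-\alpha$ and, if $s_\beta v<v$, has second letter $\beta$. Let $b$ be the first index with $\alpha_b=\beta$. Then the valuation of $D_\alpha$ is that of a compatible pair $(\nu_\alpha,X_\alpha)$ in $M_{\mathbf i}$, where
\[
X_\alpha=t_1t_b^{\varepsilon_b},\qquad\nu_\alpha(t_1)=1,\qquad
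\nu_\alpha(h_+^\lambda h_-^\mu)=-\langle u\lambda,\alpha^\vee\rangle-\langle v\mu,\beta^\vee\rangle .
\]
\end{prop}

\begin{proof}
To find the valuation, we may assume by Lemma \ref{lem:reduce} that $\Gamma_1=\{\alpha\}$ and $T'$ is trivial. The points $y=x_{-\alpha}(t)w$, with $t\in\C$ and $w\in B_+s_\alpha uB_+$, form an open subset of $P_1uB_+$. On it $D_\alpha$ is given by $t=0$. Such a point lies in $Y$ if and only if $y\in x_{-\beta}(t)\dot s_\beta B_-vB_-$. Since $\alpha\neq\beta$, this set is stable under left multiplication by $x_{-\alpha}(\C)$, so the condition reads
\begin{equation}\label{eq:member}
w\in x_{-\beta}(t)\dot s_\beta B_-vB_- .
\end{equation}
For $t\ne0$, a computation in $SL_2$ gives
\begin{equation}\label{eq:sl2}
x_{-\alpha}(t)\in x_\alpha(1/t)\,\dot s_\alpha t^{\alpha^\vee}N_+,\qquad
x_\beta(-1/t)x_{-\beta}(t)\dot s_\beta\in N_-(-t)^{-\beta^\vee}.
\end{equation}
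The subgroups $x_{-\alpha}$ and $x_\beta$ commute, so $F(y)=x_\beta(-1/t)y=x_{-\alpha}(t)x_\beta(-1/t)w$. In particular $t=t_1$. There are two cases.

1. Let $s_\beta v<v$. On the torus, $F(y)=x_{-\alpha}(t_1)x_\beta(t_2)z$, where $z$ runs over the torus of the rest of the word. So
\[
y=x_{-\alpha}(t_1)x_\beta(s)z,\qquad s=(1+t_1t_2)/t_1 .
\]
The birational map $(t_1,s,z)\mapsto y$ is regular along $t_1=0$. There \eqref{eq:member} holds and the map is generically injective. So the valuation of $D_\alpha$ is the order in $t_1$ in the coordinates $(t_1,s,z)$. This is the valuation of the pair with $X_\alpha=t_1t_2$, $\nu_\alpha(t_1)=1$, $\nu_\alpha(t_2)=-1$, and $\nu_\alpha=0$ on the other coordinates.

2. Let $s_\beta v>v$. The sets in \eqref{eq:member}, for $t\in\C$, partition $B_-s_\beta vB_-$. Thus $y\mapsto w$ identifies our open subset of $Y$ with $G^{s_\alpha u,s_\beta v}$. If $F(y)=x_{-\alpha}(t_1)z$, then $w=x_\beta(1/t_1)z$. So $M_{\mathbf i}$ becomes the chart of the word obtained by replacing the first letter with $\beta$, with first parameter $1/t_1$. The divisor $D_\alpha$ becomes the locus where the first pair of flags is $(B_+,\dot s_\beta B_-)$, which is not opposite. Proposition \ref{prop:std}(1) now gives the stated $X_\alpha$ and $\nu_\alpha(t_1)$.

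In both cases, \eqref{eq:sl2} shows that $t^{u^{-1}\alpha^\vee}h_+(F(y))$ and $t^{v^{-1}\beta^\vee}h_-(F(y))$ extend to $H$-valued maps at $t=0$. This gives the third formula.

It remains to prove compatibility, now for the original $T,T'$. The bracket is regular on $Y$, so $\omega(\cdot,X_\alpha)=d\nu_\alpha$ for some $d\in\C$, by Lemma \ref{lem:mut}(3). We find $d$ on $G^{u,v}$. At $x=n\dot uhn'$, the covector $d\log h_+^\lambda$ is represented by $a=\Ad_n(u\lambda)\in u\lambda+\n_+$, and $\Ad_x^{-1}a\in\lambda+\n_+$. By \eqref{eq:pi} for the trivial triples, its Hamiltonian vector is
\[
\Ad_x(R_0'-1)\lambda-(R_0-1)u\lambda .
\]
The function $X_\alpha$ has weight $\beta-\alpha$ under left multiplication by $H$, and is invariant under right multiplication. So \eqref{eq:R0} gives
\[
\omega(h_+^\lambda,X_\alpha)=(\alpha-\beta)\big((R_0-1)u\lambda\big)=-(\alpha,u\lambda).
\]
Hence $d=(\alpha,\alpha)/2$.
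\end{proof}

\subsection{The initial seed}

Fix any double reduced word $\mathbf i$. By Proposition \ref{prop:std}(3), the chart of Proposition \ref{prop:new} is joined to $M_{\mathbf i}$ by mutations of the standard structure. Their variables $X_k$ are invariant under the action of $H\times H$ on $G^{u,v}$, whereas $X_\alpha$ has weight $(\gamma\alpha-\alpha,0)\ne0$. So Lemma \ref{lem:mut}(2) applies at every step. It shows that $D_\alpha$ is given in $M_{\mathbf i}$ too by a compatible pair $(\nu_\alpha,X_\alpha)$, with the same weight.

By inversion, each $D'_\alpha$ is given by a compatible pair $(\nu'_\alpha,X'_\alpha)$, where $X'_\alpha$ has weight $(0,\pm(\gamma'\alpha-\alpha))$ and
\[
\nu'_\alpha(h_+^\lambda h_-^\mu)=\langle\lambda,\alpha^\vee\rangle+\langle\mu,(\gamma'\alpha)^\vee\rangle .
\]
Inversion changes the signs of the parameters $t_a$, but these signs cancel in $t_1t_b^{\varepsilon_b}$.

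The weights of the new variables are linearly independent, so the $X_a$, $X_\alpha$ and $X'_\alpha$ are multiplicatively independent. They account for all prime divisors of $Y$ outside the torus. We have therefore obtained a seed on $Y$, and it does not depend on $R_0,R_0'$. Let $\mathcal C$ be its mutation class. With Theorem \ref{thm:poisson} and Lemma \ref{lem:smooth}, this proves the first part of Theorem \ref{thm:main}.

\subsection{Stable variables and compatible brackets}

\begin{proof}[Proof of Theorem \ref{thm:main}(1)--(3)]
(1) A central subgroup acts freely on $Y$ and fixes all the $X_k$ and $t_a$. Each $\nu_k$ takes the value $\pm1$ on an invariant element of $M_{\mathbf i}$. Indeed, this holds in some chart by Propositions \ref{prop:std} and \ref{prop:new}, and the maps in the proof of Lemma \ref{lem:mut} are equivariant. So the pairs and their valuations restrict to the invariant sublattice, and give a seed on the quotient.

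For the adjoint group, this sublattice has the basis $t_a$, $h^\alpha$ ($\alpha\in\Delta$). Every simple root occurs in $\mathbf i$. So the weight map to $Q\oplus Q$ is onto, and the standard $X_a$ form a basis of its kernel. The vectors $\gamma\alpha-\alpha$ are part of a basis of $Q$, since they are the edges of a disjoint union of paths on $\Delta$. Hence all the $X_k$ together are part of a basis, and the quotient by them is the character group of $H_T\times H_{T'}$. It has rank $k_T+k_{T'}$. Finally, $F$ is $H_T\times H_{T'}$-equivariant.

(2) By Proposition \ref{prop:std}(4), the map $(\nu_k)$ is onto if and only if the new $\nu_\alpha,\nu'_\alpha$ are jointly onto on the functions $h_+^\lambda h_-^\mu$. By the formulas above, this is the stated condition.

(3) Proper parabolic subgroups of an affine Weyl group are finite. So there is a number $N$ such that
\begin{equation}\label{eq:long}
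\text{any $N$ consecutive letters of a reduced word include all simple roots.}
\end{equation}
For long $u$, the standard quiver is connected. Indeed, $\nu_{a^+}(X_a)\ne0$ connects the vertices with a given simple root. In a word with all negative letters first, Proposition \ref{prop:std}(2) and \eqref{eq:long} connect adjacent simple roots. Each new vertex is attached to the standard quiver, since $\nu_b(X_\alpha)\ne0$ in Proposition \ref{prop:new}. Mutations preserve connected components, so the quiver of $\mathcal C$ is connected.

Suppose all charts are log canonical for another bracket, with form $\tilde\omega$. That bracket is regular on the adjacent tori, so $\tilde\omega(\cdot,X_k)=c_k\,\omega(\cdot,X_k)$ by Lemma \ref{lem:mut}(1),(3). Skew-symmetry gives $c_j=c_k$ whenever $b_{jk}\ne0$. So all $c_k$ equal one constant $c$. Then $\tilde\omega-c\omega$ is a form on $M/\langle X_k\rangle_{k\in I}$, that is, a bivector of the global toric action.
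\end{proof}

\begin{rem}
Let $\g$ have type $A_{n-1}^{(1)}$ with $n\ge3$, and let $T'=T$. For a triple $\alpha\mapsto\beta$ of minimal size, condition (2) holds whenever $v^{-1}\beta$ is a simple root other than $\beta$. There are infinitely many such $v$. This gives an exhausting family of cells whose coordinate rings are upper cluster algebras, a loop analogue of \cite{E1,E2}.

For the triple $\alpha_i\mapsto\alpha_{i+1}$, $1\le i\le n-1$, with indices modulo $n$, condition (2) never holds. Indeed, $\sum i\alpha_i^\vee$ and its image under $\gamma$ are $W$-invariant modulo $n$. This is why Theorem \ref{thm:main} is stated in the generality of Section \ref{sub:cluster}.
\end{rem}

\section{Complete integrability}\label{sec:int}

Let $\g$ be affine and $R'_\pm=R_\pm$ a trigonometric R-matrix. Take a one-parameter subgroup of $H$ on which all simple roots agree and are nontrivial. By left multiplication it preserves $Y$ and the tori of the charts $M_{\mathbf i}$, and it rescales $q$ nontrivially. So $Z^{u,v}$ is smooth, it is irreducible because these tori are dense in it, and taking closures commutes with restriction to $q=1$.

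\begin{proof}[Proof of Theorem \ref{thm:loop}]
(1) It is enough to treat a standard cell $G^{u',v'}$. Let $v''$ be the longest element of $W_2v'W_2$. By \eqref{eq:long}, $u\ge u'$ and $v\ge v''$ for all long $u,v$. The closure of $G^{u,v}$ then contains $G^{u,v''}$. Since $F$ is an automorphism of $B_+uB_+$, the closure of $Y$ contains $F^{-1}(G^{u,v''})$. This set and $G^{u,v''}$ are both open in $P_1uP_1\cap P_2v''P_2$, which is irreducible (see the proof of Lemma \ref{lem:smooth}). So the closure of $Y$ contains that of $G^{u,v''}$, and hence $G^{u',v'}$.

(2) Adding a positive multiple of $\delta$ to a root of $\Phi_1$ gives positive coefficients outside $\Gamma_1$. So $\tau_1\Phi_1^+$ and $\tau_1^{-1}\Phi_1^-$ consist of roots of $\uu_1$. This gives \eqref{eq:free}, and $u$ is admissible by \eqref{eq:long}.

Let $y\in Z^{u,v}$ be generic, and let $\zz$ be the kernel of $\Ad_y-1$ on $\Ls$. By Lemma \ref{lem:generic}, $y(\zeta)$ is regular for every $\zeta\in\C^*$. So $\Ad_{y(\zeta)}-1$ has constant rank on the affine curve $\C^*$. By Steinberg's theorem \cite{St}, the gradients of the fundamental characters of $S$ form a basis of its kernel at every point. It follows, after averaging over the diagram automorphism in the twisted case, that
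\[
\zz=\operatorname{span}\{\nabla f:f\text{ a spectral invariant}\},\qquad\zz^\perp=(\Ad_y-1)\Ls .
\]
For $a\in\zz$, formula \eqref{eq:pi} gives $\pi_ya=(\Ad_y-1)R_+a\in\zz^\perp$. So the spectral invariants commute.

Conversely, let $\xi$ be tangent to $Z^{u,v}$ and annihilate all spectral invariants. Then $\xi=(\Ad_y-1)\eta$ with $\eta\in\Ls$. By Lemma \ref{lem:local},
\[
(\eta,\eta)=(p_1,p_2)+(z_1,z_2),\qquad(p_1,p_2)\in\kk,\quad z_1,z_2\in\zz .
\]
Put $a=p_1-p_2=z_2-z_1\in\zz$. By \eqref{eq:d}, $p_1=R_+a$, and so $\xi=(\Ad_y-1)p_1=\pi_ya$.

Thus the span $E\subset T_y^*Z^{u,v}$ of the differentials of the spectral invariants satisfies $\pi_yE=E^\perp$. In particular $E^\perp\subset\operatorname{im}\pi_y$, so $\ker\pi_y\subset E$. Hence
\[
\dim E-\dim\ker\pi_y=\dim Z^{u,v}-\dim E,
\]
which says that $\dim E=\dim Z^{u,v}-\frac12\rank\pi_y$.
\end{proof}

This argument is a linear algebra counterpart of the deformation theory used by Hurtubise and Markman \cite{HM} for elliptic Sklyanin systems.

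\section{Technical results and computations}\label{sec:tech}

\subsection{Mutations}

The first two parts of the next lemma are a form of the mutation invariance proved in \cite{GHK}.

\begin{lem}\label{lem:mut}
Let $(\nu,X)$ be a pair in a log canonical chart $M$, and let $M'=\{m(1+X)^{-\nu(m)}:m\in M\}$. In (1) and (2), assume that the pair is compatible.
\begin{enumerate}
\item $M'$ is a log canonical chart. The two tori coincide away from $1+X=0$. The divisor $1+X=0$ of the new torus has valuation $\val_{\nu,X}$. That of the old torus has the valuation of a compatible pair $(\nu',X^{-1})$ in $M'$.
\item Let $(\nu_1,X_1)$ be a compatible pair with $X_1\ne X^{\pm1}$, and put $b=\nu(X_1)$. Then $\val_{\nu_1,X_1}$ is the valuation of a compatible pair in $M'$ whose second entry is $X_1(1+X^{-\sgn b})^{-b}$.
\item If the bracket preserves the valuation ring of $\val_{\nu,X}$, then $\omega(\cdot,X)$ is a multiple of $\nu$.
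\end{enumerate}
\end{lem}

\begin{proof}
For $\epsilon=\pm1$, the map $\sigma_\epsilon(m)=m(1+X^\epsilon)^{-\nu(m)}$ is an isomorphism $M\to M'$. It extends to a field automorphism that fixes $X$. It preserves the bracket when $\omega(\cdot,X)$ is a multiple of $\nu$.

(1) Take $\nu'=-\nu\sigma_1^{-1}$. All claims can be read from the relation $m_1=\sigma_1(m_1)(1+X)$, where $\nu(m_1)=1$.

(2) By skew-symmetry of $\omega$, the numbers $\nu_1(X)$ and $b$ have opposite signs or both vanish. Choose $\epsilon$ with $\nu_1(X^\epsilon)\ge0$. Let $A$ be the ring spanned by the $m$ with $\nu_1(m)\ge0$. Let $\mathfrak q$ be its prime ideal generated by $1+X_1$ and the $m$ with $\nu_1(m)>0$. Then $1+X^\epsilon\notin\mathfrak q$. For $b=0$ this uses that $X$ is primitive and $X\ne X_1^{\pm1}$.

The map $\sigma_\epsilon$ is an automorphism of $A[(1+X^\epsilon)^{-1}]$. It multiplies each $m$ by a unit, and it fixes $X_1$ modulo the ideal generated by the $m$ with $\nu_1(m)>0$. So it preserves the extension of $\mathfrak q$, and hence $\val_{\nu_1,X_1}$. The required pair is $(\nu_1\sigma_\epsilon^{-1},\sigma_\epsilon X_1)$.

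(3) Let $m\in\ker\nu$ and $s=(1+X)/m_1$. Both lie in the valuation ring, and
\[
\{m,s\}=\omega(m,X)\,mX/m_1-\omega(m,m_1)\,ms .
\]
This lies in the valuation ring only if $\omega(m,X)=0$.
\end{proof}

\subsection{Geometry of the cell}

Let $\Omega\subset P_1uP_1'\times P_2vP_2'$ be the set of $(y_1,y_2)$ with $y_1=p\dot uhp'$ and $\gamma(p)^{-1}y_2\gamma'(p')^{-1}\in B_-vB_-$. So $Y$ is the intersection of $\Omega$ with the diagonal.

\begin{lem}\label{lem:smooth}
The cell $Y$ is smooth, and $\varphi$, $\varphi'$ are smooth morphisms on it. Hence $Y\cap B_+uB_+$ is dense in $Y$, and $Y$ is irreducible of dimension $\ell(u)+\ell(v)+\dim H$.
\end{lem}

\begin{proof}
The set $\mathcal P=P_1uP_1'\cap P_2vP_2'$ is an $H$-torsor over an open subset of $P_1uP_1'/B_+\times P_2vP_2'/B_-$. It is therefore smooth, irreducible and finite dimensional. Its tangent space at $y$ is the intersection of the diagonal with
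\[
V=(\p_1+\Ad_y\p_1')\oplus(\p_2+\Ad_y\p_2').
\]
Since $\dd_-\subset V$ is a complement to the diagonal, $V=\dd_-\oplus T_y\mathcal P$.

Near a point $y\in Y$, choose lifts $g(y_1)\in G_1$ and $g'(y_1)\in G_1'$ of $\varphi(y_1)$ and $\varphi'(y_1)$. Put
\[
\rho(y_1,y_2)=\big(\varphi'(y_1),\ \gamma(g)^{-1}y_2\gamma'(g')^{-1}B_-\big)\in(B_1'^-\backslash G_1')\times P_2vP_2'/B_- .
\]
The differential of $\rho$ is onto on $V$. Left multiplication by $K$ preserves the first component of $\rho$ and the $B_-$-orbit of the second. So does left multiplication by pairs $(h_1,h_2)\in H\times H$ with $h_1^\alpha=h_2^{\gamma\alpha}$ for $\alpha\in\Gamma_1$. By \eqref{eq:R0} and \eqref{eq:d}, $d\rho(\dd_-)$ is tangent to $\{\varphi'(y)\}\times B_-vB_-/B_-$.

Hence the restriction of $\rho$ to $\mathcal P$ is transversal to this orbit. So $Y$ is smooth and $\varphi'$ is a submersion on it. Inversion gives the same for $\varphi$. The preimages of the open Schubert cells are then dense, and $Y\cap B_+uB_+\cong G^{u,v}$.
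\end{proof}

\begin{lem}\label{lem:reduce}
Let $\alpha\in\Gamma_1$ and $\beta=\gamma\alpha$. Let $T_\alpha$ be the triple $\alpha\mapsto\beta$ of minimal size, and $F_\alpha$ the map $F$ for $(T_\alpha,\emptyset)$. There is an isomorphism
\[
\Psi:\ Y\cap(B_+uB_+\cup B_+s_\alpha uB_+)\longrightarrow G^{u,v}_{T_\alpha,\emptyset}
\]
that preserves both Bruhat cells and satisfies $F=F_\alpha\Psi$ on the larger one. The $D_\alpha$ and $D'_\alpha$ are prime divisors, and they are all the prime divisors of $Y$ outside $B_+uB_+$.
\end{lem}

\begin{proof}
The right half of $F$ is defined wherever $\varphi'$ lies in the open cell. It preserves $\varphi$, and it replaces $T'$ by the trivial triple in \eqref{eq:cell}. So to construct $\Psi$ we may take $T'$ trivial.

Let $\chi:N_+\to\C$ be the additive character that reads the coordinate of $x_\alpha$. The Lang map of $T_\alpha$ is $\Lambda_\alpha(n)=x_\beta(-\chi(n))n$. Since $\alpha\ne\beta$,
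\[
\Theta(n):=\Lambda_\alpha^{-1}\Lambda(n)=\theta(n)\,n,\qquad\theta(n)=x_\beta\big(\chi(\Lambda(n))\big)\gamma(n)^{-1}.
\]
We have $\Lambda(nx_\alpha(s))=x_\beta(-s)\Lambda(n)x_\alpha(s)$, and so $\theta(nx_\alpha(s))=\theta(n)$. Also $\theta$ is right $U_1$-invariant. Thus the bijection $\Theta$ of $N_+$ commutes with right multiplication by $U_1x_\alpha(\C)$, and so does its inverse.

For $y\in n\dot uB_+$ or $y\in n\dot s_\alpha\dot uB_+$, put $\Psi(y)=\theta(n)y$. The class of $n$ modulo $U_1x_\alpha(\C)$ is a regular function of $y$ on the union of the two cells. Indeed, it is the coordinate of the image of $\varphi(y)$ in the open cell of $G_1/P$, where $P\supset B_1^-$ is the minimal parabolic subgroup of $\alpha$. So $\Psi$ is an automorphism of this union, and its inverse is built in the same way from $\Theta^{-1}$.

Clearly $F=F_\alpha\Psi$. A point $n\dot s_\alpha\dot ub$, with $b\in B_+$, lies in $Y$ if and only if $\Lambda(n)\dot s_\alpha\dot ub\in\dot s_\beta B_-vB_-$. Since $\Lambda=\Lambda_\alpha\Theta$, the map $\Psi$ matches the two exotic cells on the smaller Bruhat cell too.

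The set $\dot s_\beta B_-vB_-$ is stable under left multiplication by $x_\beta(\C)$. So
\[
Y\cap B_+s_\alpha uB_+\cong B_+s_\alpha uB_+\cap\dot s_\beta B_-vB_- .
\]
If $s_\beta\le w$, then a generic pair of flags in the irreducible variety
\[
\Sigma_w=B_+wB_+/B_+\times\dot s_\beta B_-vB_-/B_-
\]
is opposite, because the closure of $\Sigma_w$ contains $(\dot s_\beta B_+,\dot s_\beta B_-)$. The intersection above is an $H$-torsor over the set of opposite pairs in $\Sigma_{s_\alpha u}$. It is therefore irreducible of dimension $\dim Y-1$. Inversion gives the same for $D'_\alpha$.

By Lemma \ref{lem:smooth}, any other prime divisor outside $B_+uB_+$ has its generic point in some $B_+wB_+$ with $w=s_\alpha us_{\alpha'}$, $\alpha\in\Gamma_1$, $\alpha'\in\Gamma_1'$. Put $\beta'=\gamma'\alpha'$. Applying $\Theta$ on the left and its analogue on the right, we get
\[
Y\cap B_+wB_+\cong B_+wB_+\cap\dot s_\beta B_-vB_-\dot s_{\beta'} .
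\]
The map $y\mapsto(yB_+,y\dot s_{\beta'}^{-1}B_-)$ sends the right side to non-opposite pairs in $\Sigma_w$, with fibres of dimension $\dim H+1$. So its dimension is at most $\ell(w)+\ell(v)+\dim H=\dim Y-2$.
\end{proof}

\subsection{Generic loops}

Here $u,v$ are as in Theorem \ref{thm:loop}(2).

\begin{lem}\label{lem:generic}
For generic $y=p\dot uhp'\in Z^{u,v}$, one has $\bar p'\bar p\in B_1^-w_1B_1^-$, and $y(\zeta)$ is a regular element of $S$ for all $\zeta\in\C^*$.
\end{lem}

\begin{proof}
Factor $x=F(y)$ as $x^{(1)}z_-z_+h\,x^{(2)}$. Here $x^{(1)},x^{(2)}$ are products along negative words for $w_1$, $z_-$ along a negative word for $u_0$, and $z_+$ along a positive word for $v$. Then $\varphi(x)=x^{(1)}\dot w_1B_1^-$ depends only on $x^{(1)}$, and it runs over a dense set of flags. The same holds for $\varphi'(x)$ and $x^{(2)}$. By \eqref{eq:Finv}, $\varphi(y)$ and $\varphi'(y)$ are obtained from these flags by automorphisms of the open cells. So $(\varphi,\varphi')$ is dominant, which proves the first claim.

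Fix all parameters except those of $z_-$. By \eqref{eq:Finv}, $y=az_-b$ with fixed loops $a,b$. Fix also $\zeta$. The values at $\zeta$ of the subgroups $x_{-\alpha}$, $\alpha\in\Delta$, generate $S$, since $\n_-$ evaluates onto $\mathfrak s$. So multiplying by a segment of the word that contains all simple roots raises the dimension of the closure of the image, until that closure is $S$.

By \eqref{eq:long}, for long $u_0$ the word splits into two halves, each giving a dominant map to $S$. Their product is a submersion wherever one of them is, hence outside a set of codimension two. The non-regular elements of $S$ form a set of codimension three \cite{St}. So for each $\zeta$, the parameters with $y(\zeta)$ non-regular form a set of codimension at least two. The union of these sets over $\zeta\in\C^*$ is not dense.
\end{proof}

The normal form in the next proof is adapted from the treatment of fundamental alcoves in \cite{GHKR}.

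\begin{lem}\label{lem:local}
Let $y$ be as in Lemma \ref{lem:generic}, and let $\zz=\ker(\Ad_y-1)\subset\Ls$. If $\eta\in\Ls$ and $(\Ad_y-1)\eta$ is tangent to $Z^{u,v}$, then $(\eta,\eta)\in\kk+(\zz\oplus\zz)$.
\end{lem}

\begin{proof}
Put $\mathbf U=U_1\times U_2$ and $\mathbf N=\{(s,\gamma(s)):s\in G_1\cap N_-\}$. Both are subgroups of $K$, and $\mathbf U$ is normal. Lift $y$ to $G^{\rm der}$.

1. Write $y=p\dot uhp'=\gamma(p)\,b\,\dot vh'b'\,\gamma(p')$ with $b,b'\in N_-$. By \eqref{eq:free}, $\dot u^{\pm1}$ conjugates $G_1\cap N_-$ into $U_1$. So we can change $p,p'$ to make $b,b'\in U_2$. Thus $(y,y)=k\mathbf wk'$, with $k,k'\in K$ and $\mathbf w\in\dot uH\times\dot vH$. The same argument shows that $\Omega=K(\dot uH\times\dot vH)K$. Applied in the Lie algebra, it shows that the tangent space to $\Omega$ at any $\mathbf g\in(\dot uH\times\dot vH)K$ is
\begin{equation}\label{eq:tangent}
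(\h\oplus\h)+\kk+\Ad_{\mathbf g}\kk .
\end{equation}

By the choice of $\tau_1,\tau_2$, both $\mathbf w$ and $\mathbf w^{-1}$ conjugate $\mathbf N$ into $\mathbf U$. By Lemma \ref{lem:generic}, $k'k\in\mathbf N\mathbf w_1\mathbf N\mathbf U$, where $\mathbf w_1\in K$ represents $(w_1,w_2)$. Permuting the factors cyclically, we see that $(y,y)$ is $K$-conjugate to an element of $\mathbf N\mathbf w\mathbf N\mathbf w_1\mathbf U\subset\mathbf U\mathbf w\mathbf w_1\mathbf U$. Hence it is $K$-conjugate to some $\mathbf g\in\boldsymbol\tau\mathbf U$, where $\boldsymbol\tau=\mathbf w\mathbf w_1$ represents $(\tau_1,\tau_2)$.

2. Grade $\Ls\oplus\Ls$ as follows. A root vector in the first summand has degree the sum of the coefficients of its root outside $\Gamma_1$. In the second summand, take minus the sum outside $\Gamma_2$. The part of positive degree is $\uu_1\oplus\uu_2$. Complete all spaces and groups in the positive direction.

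The completed algebra is $\cc\oplus\mm^+\oplus\mm^-$. Here $\cc$ is the closed span of the Cartan subalgebras and the imaginary root spaces. The spaces $\mm^+$ and $\mm^-$ are the closed spans of the real root vectors whose degree is raised, respectively lowered, by $\boldsymbol\tau$. This uses that the $\tau_i$ are regular. The algebra $\cc$ consists of loops in a Cartan subalgebra of $\mathfrak s$, and $\boldsymbol\tau$ of loops in the corresponding torus. So $\cc$ is abelian, is fixed by $\boldsymbol\tau$, and preserves $\mm^\pm$.

For $\alpha\in\Phi_1^\pm$, both components of $(e_\alpha,\gamma e_\alpha)$ lie in $\mm^\pm$, by the sign conditions on $\tau_1,\tau_2$. Hence
\[
\kk=(\kk\cap\cc)\oplus\kk^+\oplus\kk^-,\qquad\kk^\pm=\kk\cap\mm^\pm .
\]

3. We claim that $\mathbf g$ is $\mathbf U$-conjugate to an element of $\boldsymbol\tau\exp\cc_{>0}$. Let $\mathbf U_j$ be the normal subgroup of $\mathbf U$ in degrees at least $j$. Suppose $\mathbf g\in\boldsymbol\tau\exp(\cc_{>0})\mathbf U_j$. Write $\mathbf g\in\boldsymbol\tau'a^+a^-\mathbf U_{j+1}$, with $\boldsymbol\tau'\in\boldsymbol\tau\exp\cc_{>0}$ and $a^\pm\in\exp\mm^\pm_j$. Both $\boldsymbol\tau'a^+\boldsymbol\tau'^{-1}$ and $\boldsymbol\tau'^{-1}a^-\boldsymbol\tau'$ lie in $\mathbf U_{j+1}$. Two cyclic permutations therefore bring $\mathbf g$ into $\boldsymbol\tau'\mathbf U_{j+1}$. They are conjugations by elements of $\mathbf U_j$, so the process converges. Conjugation by $\mathbf U$ preserves the form of \eqref{eq:tangent}.

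4. Now let $\mathbf g\in\boldsymbol\tau\exp\cc_{>0}$ and $A=\Ad_{\mathbf g}$. Then $A$ is the identity on $\cc$ and preserves $\mm^\pm$. It raises degrees on $\mm^+$, and $A^{-1}$ raises degrees on $\mm^-$. So $A-1$ is bijective on $\mm^\pm$, and
\[
(A-1)\kk^+=\kk^+\supset A\kk^+,\qquad(A-1)\kk^-=A\kk^-\supset\kk^- .
\]
The vectors of \eqref{eq:tangent} that are tangent to $G^{\rm der}\times G^{\rm der}$ thus project into $\cc\oplus\kk^+\oplus A\kk^-$. The preimage of this space under $A-1$ is $\cc+\kk=\ker(A-1)+\kk$.

Conjugating back, we get the statement of the lemma for the completions. The operator $\Ad_y-1$ is linear over a ring of Laurent polynomials, so $\zz$ is dense in its kernel on each of the two completed summands. Since the completion of $\kk$ is open, the components in the kernel can be chosen in $\zz$. The remaining term is then polynomial, and lies in $\kk$.
\end{proof}

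\begin{thebibliography}{99}

\bibitem{AM} R.~Abedin and S.~Maximov, \emph{Classification of classical twists of the standard Lie bialgebra structure on a loop algebra}, J. Geom. Phys. 164 (2021).

\bibitem{BD} A.~Belavin and V.~Drinfeld, \emph{Solutions of the classical Yang--Baxter equation for simple Lie algebras}, Funct. Anal. Appl. 16 (1982).

\bibitem{BFZ} A.~Berenstein, S.~Fomin and A.~Zelevinsky, \emph{Cluster algebras III: Upper bounds and double Bruhat cells}, Duke Math. J. 126 (2005).

\bibitem{E1} I.~Eisner, \emph{Exotic cluster structures on $SL_n$ with Belavin--Drinfeld data of minimal size, I}, arXiv:1412.5352.

\bibitem{E2} I.~Eisner, \emph{Exotic cluster structures on $SL_n$ with Belavin--Drinfeld data of minimal size, II}, arXiv:1511.08234.

\bibitem{ES} I.~Eisner and S.~Stella, \emph{Exotic cluster structures on $Sp_{2n}$}, arXiv:2611.22053.

\bibitem{FG} V.~Fock and A.~Goncharov, \emph{Cluster $\mathcal X$-varieties, amalgamation, and Poisson--Lie groups}, Progr. Math. 253, Birkh\"auser, 2006.

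\bibitem{FM} V.~Fock and A.~Marshakov, \emph{Loop groups, clusters, dimers and integrable systems}, in: Geometry and quantization of moduli spaces, Birkh\"auser, 2016.

\bibitem{GSV1} M.~Gekhtman, M.~Shapiro and A.~Vainshtein, \emph{Cluster structures on simple complex Lie groups and Belavin--Drinfeld classification}, Mosc. Math. J. 12 (2012).

\bibitem{GSV2} M.~Gekhtman, M.~Shapiro and A.~Vainshtein, \emph{A plethora of cluster structures on $GL_n$}, arXiv:1902.02902.

\bibitem{GSV3} M.~Gekhtman, M.~Shapiro and A.~Vainshtein, \emph{A unified approach to exotic cluster structures on simple Lie groups}, arXiv:2308.16701.

\bibitem{GSV4} M.~Gekhtman, M.~Shapiro and A.~Vainshtein, \emph{Periodic staircase matrices and generalized cluster structures}, Int. Math. Res. Not. (2022).

\bibitem{GK} A.~Goncharov and R.~Kenyon, \emph{Dimers and cluster integrable systems}, Ann. Sci. \'Ec. Norm. Sup\'er. 46 (2013).

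\bibitem{GHKR} U.~G\"ortz, T.~Haines, R.~Kottwitz and D.~Reuman, \emph{Affine Deligne--Lusztig varieties in affine flag varieties}, Compos. Math. 146 (2010).

\bibitem{GHK} M.~Gross, P.~Hacking and S.~Keel, \emph{Birational geometry of cluster algebras}, Algebr. Geom. 2 (2015).

\bibitem{HM} J.~Hurtubise and E.~Markman, \emph{Elliptic Sklyanin integrable systems for arbitrary reductive groups}, Adv. Theor. Math. Phys. 6 (2002).

\bibitem{Ku} S.~Kumar, \emph{Kac--Moody groups, their flag varieties and representation theory}, Progr. Math. 204, Birkh\"auser, 2002.

\bibitem{SW} L.~Shen and D.~Weng, \emph{Cluster structures on double Bott--Samelson cells}, Forum Math. Sigma 9 (2021).

\bibitem{St} R.~Steinberg, \emph{Regular elements of semisimple algebraic groups}, Publ. Math. IH\'ES 25 (1965).

\bibitem{W1} H.~Williams, \emph{Double Bruhat cells in Kac--Moody groups and integrable systems}, Lett. Math. Phys. 103 (2013).

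\bibitem{W2} H.~Williams, \emph{Cluster ensembles and Kac--Moody groups}, Adv. Math. 247 (2013).

\bibitem{Y} M.~Yakimov, \emph{Symplectic leaves of complex reductive Poisson--Lie groups}, Duke Math. J. 112 (2002).

\end{thebibliography}

\end{document}
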